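# Étale Quillen patching and the Bass–Quillen conjecture in mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Quillen patching holds for the étale topology, over any ring, for vector bundles and for torsors under totally isotropic reductive groups. This removes from the theorem of Guo and Liu the hypothesis that the group comes from the base ring, and proves the Bass–Quillen conjecture for torsors over all unramified regular rings. We also allow semistable reduction in place of smoothness. As a result, the classical Bass–Quillen conjecture holds for a class of ramified regular rings of every dimension, including $\mathbb Z_p[[x_1,\dots,x_n]]/(p-x_1\cdots x_n)$.

## 1. Introduction

Write $t=(t_1,\dots,t_N)$. Let $E$ be a torsor over $A[t]$. For an $A$-algebra $S$ and $a\in S^N$, let $E(a)$ be the pullback of $E$ along $t\mapsto a$. We call $E$ *extended* if it is isomorphic to the pullback of $E(0)$.

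A reductive $A$-group $G$ is *totally isotropic* if, over each local ring of $A$, every simple factor of $G^{\mathrm{ad}}$ has a proper parabolic subgroup. Examples are split groups, and $\mathrm{GL}_r(\mathcal A)$ for an Azumaya algebra $\mathcal A$ and $r\ge2$. An algebra is *ind-smooth* if it is a filtered colimit of smooth algebras.

The Bass–Quillen conjecture for torsors predicts that
$$H^1_{\mathrm{Nis}}(A,G)\xrightarrow{\ \sim\ }H^1_{\mathrm{Nis}}(A[t],G)\tag{BQ}$$
for $A$ regular and $G$ totally isotropic. The case $G=\mathrm{GL}_r$ is the classical conjecture on projective modules.

### Known results

- For $\mathrm{GL}_r$, the conjecture is known when $A$ is unramified, or geometrically regular over a Dedekind ring (Quillen, Suslin, Lindel, Popescu; see [Qu, Lin, Po1]). For arbitrary regular rings it is known in dimension at most $2$ (Horrocks, Murthy, Quillen, Suslin; see [Lam]). Dimension $3$ is due to Rao [Rao] and, in residue characteristics $2$ and $3$, to Li [Li].
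- For general $G$, it is known when $A$ contains a field. This is due to Stavrova [St2] and Česnavičius [Č2], after [Rag] and [AHW].
- Guo and Liu [GL2, Theorem 4.1] proved (BQ) when $A$ is ind-smooth over a Prüfer ring $R$ and **$G$ is defined over $R$**.

The related Grothendieck–Serre conjecture is now known for unramified regular rings [ČF, Liu]. To my knowledge, (BQ) for groups not defined over the base has remained open, even for $A$ smooth over $\mathbb Z_p$.

### New results

**Theorem A (étale Quillen patching).** *Let $A$ be any ring and $G$ a totally isotropic reductive $A$-group. Let $E$ be a $G$-torsor over $A[t]$ with $E(0)$ Zariski-locally trivial. Suppose that $E$ becomes extended over $A'[t]$ for some faithfully flat ind-smooth $A$-algebra $A'$, for example an étale cover. Then $E$ is extended.*

For a field $A$ this is a theorem of Raghunathan [Rag]. For general $A$ it appears to be new even for projective modules.

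Call a ring a *model* if it has one of the following forms.

- **(M1)** $V[x_1,\dots,x_n]/(x_1\cdots x_n-\pi)$, where $V$ is any valuation ring and $0\ne\pi\in V$. The case $n=1$ is $V$ itself.
- **(M2)** $V[x_1,\dots,x_n]/(x_1^{e_1}\cdots x_n^{e_n}-\pi)$, where $V$ is a discrete valuation ring with uniformizer $\pi$, and $e_i\geq1$.
- **(M3)** A regular local ring of dimension $2$.

**Theorem B.** *Let $A$ be a ring whose strict henselization at each maximal ideal is ind-smooth over a model. Let $G$ be any totally isotropic reductive $A$-group. Then every Nisnevich-locally trivial $G$-torsor $E$ over $A[t]$ with $E(0)$ Zariski-locally trivial is extended. In particular,*
$$H^1_{\mathrm{Zar}}(A,G)\xrightarrow{\ \sim\ }H^1_{\mathrm{Zar}}(A[t],G),$$
*and* (BQ) *holds whenever $H^1_{\mathrm{Zar}}(A,G)=H^1_{\mathrm{Nis}}(A,G)$.*

The hypothesis holds if $A$ is ind-smooth over a Prüfer ring, or over a regular ring of dimension at most $2$. It also holds if $A$ is semistable over a valuation ring. In the setting of Guo and Liu one has $H^1_{\mathrm{Zar}}=H^1_{\mathrm{Nis}}$ by [GL1], so Theorem B contains their theorem.

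**Corollary C.** *(BQ) holds for every totally isotropic reductive group over a regular ring whose local rings are unramified or, more generally, flat and geometrically regular over Dedekind rings.*

**Corollary D.** *Let $A$ be a regular ring. For each maximal ideal $\mathfrak m$ with $A_{\mathfrak m}$ of mixed characteristic $(0,p)$, suppose that*
$$p=(\text{unit})\cdot x_1^{e_1}\cdots x_n^{e_n}\quad\text{in }A_{\mathfrak m}^{\mathrm{sh}},$$
*where $x_1,\dots,x_n$ is part of a regular system of parameters, $e_i\ge1$, and $p\nmid e_1$. Then Theorem B applies to $A$. In particular, every finitely generated projective $A[t]$-module is extended from $A$.*

The unramified case is $n=e_1=1$.

**Corollary E.** *The classical Bass–Quillen conjecture holds for all regular rings if it holds for complete regular local rings with separably closed residue field.*

We do not prove the conjecture for all ramified regular rings. Nor do we prove new cases of the equality $H^1_{\mathrm{Zar}}(A,G)=H^1_{\mathrm{Nis}}(A,G)$, which belongs to the Grothendieck–Serre problem. Where that equality is unknown, the hypothesis on $E(0)$ in Theorem B remains.

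### Method

To prove Theorem A, we consider $E(\varphi t)$ for a rational function $\varphi$ on $\mathbb P^1_A$. We place the poles of $\varphi$ along the closure of the étale cover, and use the trivialization over the cover to extend across them. This uses the dilation trick of Quillen and Roitman [Qu, Ro], and was prompted by Liu's use of dilation on $\mathbb P^1$ [Liu, §3].

Theorem A reduces Theorem B to split groups. We treat (M1) and (M2) by successive blow-downs, in the spirit of Gubeladze's pyramidal descent [Gu]. For (M3) we adapt Murthy's argument for vector bundles.

## 2. Tools

Groups are reductive, and torsors are right torsors. Torsors and their isomorphisms descend to a finite stage of a filtered colimit of rings. For a local ring $(A,\mathfrak m)$, put $A(z)=A[z]_{\mathfrak m[z]}$. If $A$ is a valuation ring, then $A(z)$ and $A^{\mathrm{sh}}$ are valuation rings with the same value group.

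We use the following results.

**(T1) Quillen patching** ([Č1, Corollary 5.1.5]; [GL2, Theorem 3.2]). A $G$-torsor over $A[t]$ is extended if it is extended over $A_{\mathfrak m}[t]$ for every maximal ideal $\mathfrak m$.

**(T2) Horrocks' theorem for torsors** ([Č2, ČF]; see [GL2, Theorem 3.5]). Let $G$ be totally isotropic over a ring $S$. A $G$-torsor over $\mathbb A^1_S$ that is trivial away from an $S$-finite closed subscheme is trivial.

**(T3) Sectionwise constancy** (Panin–Stavrova; [ČF, Theorem 3.5]). If $S$ is semilocal, the pullbacks of a $G$-torsor over $\mathbb P^1_S$ along any two sections are isomorphic.

**(T4) Gluing.** The groupoid of $G$-torsors over $S$ is the fibre product of the groupoids over $S_1$ and $S_2$, taken over the groupoid over $S_0$, in each of these cases.

- *Milnor squares:* $S=S_1\times_{S_0}S_2$ with $S_1\to S_0$ surjective [Liu, §3].
- *Excision:* $S\to S_1$ is flat, $S/f\cong S_1/f$, $S_2=S[1/f]$ and $S_0=S_1[1/f]$. This follows by applying [SP, Tag 05ES] to coordinate rings.

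**(T5) Valuation rings** ([GL2, proof of Theorem 4.1, Step 1]). If $V$ is a valuation ring and $G$ is split, every generically trivial $G$-torsor over $V[t]$ is trivial.

**(T6) Soulé–Margaux** ([St1, Theorem 3.1]). If $G$ is split over a field $k$, every element of $G(k[z])$ is an element of $G(k)$ times a product of $k[z]$-points of root subgroups.

The first lemma is known [ČF]. We recall how it follows from the statements above.

**Lemma 2.1.** *Let $G$ be totally isotropic over a ring $S$. A $G$-torsor $\mathcal E$ over $\mathbb P^1_S$ that is trivial along $\infty$ is trivial over $\mathbb A^1_S$.*

*Proof.* Suppose first that $S$ is local. Let $S'$ be the local ring of $\mathbb P^1_S$ at the closed point of the section $\infty$. Apply (T3) over $S'$ to the tautological section and to $\infty$. This shows that $\mathcal E$ is trivial on a neighbourhood of $\infty$. The complement of that neighbourhood is $S$-finite, so $\mathcal E$ is trivial over $\mathbb A^1_S$ by (T2). It is then trivial along $0$, and by symmetry over $\mathbb P^1_S\smallsetminus\{0\}$.

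For general $S$, (T1) now shows that $\mathcal E$ is extended on both charts. Hence $\mathcal E|_0\cong\mathcal E|_1\cong\mathcal E|_\infty$ is trivial, and so is $\mathcal E|_{\mathbb A^1_S}$. ∎

**Lemma 2.2 (dilation).** *Let $h\in S$ and let $u$ be a tuple of variables. Let $H$ be a $G$-torsor over $S_h[u]$, let $H_0$ be a $G$-torsor over $S$, and let $\beta\colon H(0)\cong H_0$ be an isomorphism over $S_h$.*

*(a) For some $m\geq0$ there is a torsor $H'$ over $S[u]$ with $H'(0)\cong H_0$ and with $H'\cong H(h^mu)$ over $S_h[u]$.*

*(b) Suppose also given $P\in S$, a torsor $F$ over $S_P[u]$, an isomorphism $H\cong F$ over $S_{hP}[u]$, and an isomorphism $F(0)\cong H_0$ over $S_P$, whose composite at $u=0$ is $\beta$. Then we may also arrange that $H'\cong F(h^mu)$ over $S_P[u]$.*

*Proof.* Put $S_\infty=S_h[u]\times_{S_h}S$. Comparing homogeneous components shows that $S_\infty$ is the colimit of copies of $S[u]$ under $u\mapsto hu$. The $j$-th copy maps to $S_\infty$ by $u\mapsto(u/h^j,0)$.

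By (T4), $H$ and $H_0$ glue to a torsor $H_\infty$ over $S_\infty$. It descends to a torsor $H'$ over the $m$-th copy for some $m$. This proves (a).

In (b), we have $S_\infty[1/P]=S_{hP}[u]\times_{S_{hP}}S_P$. By (T4), the given isomorphisms identify $H_\infty[1/P]$ with the pullback of $F$ from the $0$-th copy. After increasing $m$, this identification is defined over the $m$-th copy. There the pullback of $F$ is $F(h^mu)$. ∎

## 3. Proof of Theorem A

By (T1) we may assume that $A$ is local, with residue field $k$. Then $E(0)$ is trivial, and $E$ is trivial over $A'[t]$. We must show that $E$ is trivial.

By a limit argument, $E$ is trivial over $B[t]$ for a smooth $A$-algebra $B$ with $B\otimes_Ak\neq0$. Smooth morphisms have étale quasi-sections, and étale morphisms are locally standard. So we may assume that $B$ is étale, of the form
$$B=(A[z]/P)[1/h],\qquad P\text{ monic},\qquad B\otimes_Ak\ne0.$$
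Put $\Lambda=A[z]$, so that $\Lambda_h/P=B$. Let $u=(u_1,\dots,u_N)$ be new variables.

**Step 1: extending $E(t+u/P)$ across $P=0$ where $h$ is invertible.**

The étale $\Lambda_h$-algebra $\Lambda_h\otimes_AB$ reduces modulo $P$ to $B\otimes_AB$. Since $B$ is étale, the diagonal is open and closed in $\operatorname{Spec}(B\otimes_AB)$. Invert a lift of the corresponding idempotent. This gives an étale $\Lambda_h$-algebra $\Lambda'$ with
$$\Lambda_h/P\xrightarrow{\sim}\Lambda'/P,$$
together with an $A$-algebra map $B\to\Lambda'$.

A trivialization of $E$ over $B[t]$ trivializes both $E(t+u/P)$ and $E(t)$ over $\Lambda'_P[t,u]$. The resulting isomorphism between them is the identity at $u=0$. Use it to glue $E(t+u/P)$ over $\Lambda_{hP}[t,u]$ to $E(t)$ over $\Lambda'[t,u]$, by excision. We obtain a torsor $H$ over $\Lambda_h[t,u]$ with compatible isomorphisms
$$H[1/P]\cong E(t+u/P),\qquad H|_{u=0}\cong E(t).$$

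**Step 2: extending across all of $P=0$.**

Apply Lemma 2.2(b) with $S=\Lambda[t]$, $H_0=E(t)$ and $F=E(t+u/P)$. For some $m$ we get a torsor $H'$ over $\Lambda[t,u]$ with
$$H'[1/P]\cong E(t+h^mu/P).$$

Divide in $A[z]$ to write $h^m=qP+\rho$ with $\deg\rho<\deg P$. Since $B\otimes_Ak\neq0$, the element $h$ is not nilpotent in $k[z]/P$. Thus $\rho$ is nonzero in $k[z]$.

Put $\varphi=\rho/P$. Pull $H'$ back along the $\Lambda$-algebra map $\Lambda[t,u]\to\Lambda[t]$ given by $t\mapsto-qt$ and $u\mapsto t$. The result is a torsor over $\Lambda[t]$ that extends $E(\varphi t)$.

**Step 3: passing to $\mathbb P^1$.**

The function $\varphi$ is regular on $\mathbb P^1_A\smallsetminus\{P=0\}$ and vanishes along $\infty$. So $E(\varphi t)$ is defined over $\mathbb P^1_{A[t]}\smallsetminus\{P=0\}$. It is trivial along $\infty$, because $E(0)$ is trivial.

Glue it to the torsor from Step 2 to get a torsor over $\mathbb P^1_{A[t]}$. By Lemma 2.1 with $S=A[t]$, the torsor $E(\varphi t)$ is trivial over $\Lambda_P[t]$. Specializing $z$ and rescaling $t$ gives the following.

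$(\ast)$ *If $C$ is an $A$-algebra and $c\in C$ is such that $\rho(c)P(c)$ is a unit, then $E$ is trivial over $C[t]$.*

**Step 4: conclusion.**

If $k$ is infinite, such a $c$ exists in $C=A$, and we are done.

If $k$ is finite, choose a monic $Q\in A[z]$ of large degree, at least $2$, with irreducible reduction. Then $C=A[z]/Q$ is local and finite étale over $A$. Its residue field contains an element that is not a root of $\rho P$. By $(\ast)$, $E$ is trivial over $C[t]$.

Now repeat Steps 1–3 with $(Q,1)$ in place of $(P,h)$. This time $\rho=1$ and $Q(0)$ is a unit. So $(\ast)$ applies to $c=0\in A$, and $E$ is trivial. ∎

## 4. Good rings

From here through Proposition 7.1, $G$ is a fixed split reductive group over $\mathbb Z$.

Call a $G$-torsor $E$ over $A[t]$ *admissible* if $E(0)$ is trivial and $E$ is trivial over the field $k(\mathfrak p)(t)$ for every $\mathfrak p\in\operatorname{Spec}A$. Admissibility is preserved by any base change $A\to A'$. Call $A$ *good* if all admissible torsors over $A[t]$, for all $N$, are trivial. Valuation rings, including fields, are good by (T5).

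For admissible $E$, put
$$\operatorname{Bad}(E)=\{\mathfrak p: E\text{ is nontrivial over }A_{\mathfrak p}[t]\}.$$
This set is closed in $\operatorname{Spec}A$. If $f$ vanishes on it, then $E$ is trivial over $A_f[t]$, by (T1).

We always fix a section of $E(0)$. A section of $E$ over $A'[t]$ is *normalized* if it restricts to the fixed section at $t=0$. Any section can be normalized by multiplying it by an element of $G(A')$.

**Lemma 4.1.**

1. *A filtered colimit of good rings is good.*
2. *If $A$ is good, so is $A[z]$.*
3. *Localizations of good rings are good. A ring whose local rings are good is good.*
4. *If $A\to A'$ is faithfully flat and ind-smooth, and $A'$ is good, then $A$ is good.*

*Proof.* (1) Let $E$ be admissible over $A[t]$, where $A=\operatorname{colim}A_i$. For each $\mathfrak p$, the trivialization over $k(\mathfrak p)(t)$ spreads out to a ring $(A/I)_f[t]_g$. Here $I\subset\mathfrak p$ is finitely generated, $f\notin\mathfrak p$, and some coefficient of $g$ divides $f$.

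The constructible topology is compact, so finitely many of the sets $\operatorname{Spec}(A/I)_f$ cover $\operatorname{Spec}A$. The torsor $E$, the section of $E(0)$, these finitely many trivializations and the covering property all descend to some $A_i$. Thus $E$ comes from an admissible torsor over $A_i[t]$, and is trivial.

(2) A torsor that is admissible over $A[z]$ in the variables $t$ is admissible over $A$ in the variables $(z,t)$.

(3) This is Roitman's argument. By (1) it suffices to treat $A_h$ with $A$ good. Let $E$ be admissible over $A_h[t]$. Lemma 2.2(a) gives $H'$ over $A[t]$ with $H'(0)$ trivial and $H'\cong E(h^mt)$ over $A_h[t]$. The torsor $H'(ht)$ is trivial modulo $h$ and equals $E(h^{m+1}t)$ over $A_h[t]$. It is therefore admissible, hence trivial. So $E$ is trivial. The second assertion follows from (T1).

(4) This follows from Theorem A. ∎

The next lemma is a form of Quillen's induction on the number of variables.

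**Lemma 4.2.** *Let $\mathcal C$ be a class of local rings that is stable under $A\mapsto A(z)$. Suppose that, for every $A\in\mathcal C$, the localizations at nonmaximal primes are good and admissible torsors in one variable are trivial. Then every $A\in\mathcal C$ is good.*

*Proof.* Induct on $N$. Write $t=(z,t')$ and let $E$ be admissible over $A[z,t']$. Fields are good, so $E$ is trivial over each $k(\mathfrak p)[z,t']$. Hence $E|_{t'=0}$ is admissible in one variable, and so trivial. It follows that $E$ is admissible over the base $A[z]$.

Its bad locus in $\operatorname{Spec}A[z]$ lies in the closed fibre, by the hypothesis on nonmaximal primes. It misses the generic point of that fibre, by induction applied to $A(z)$. So some monic $g\in A[z]$ vanishes on it. Then $E$ is trivial over $A[z]_g[t']$, and (T2) with $S=A[t']$ finishes the proof. ∎

We now combine Lindel's patching argument [Lin] with Theorem A.

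**Lemma 4.3.** *Let $R$ be a ring. Suppose that for every prime $\mathfrak p$ there is a local ind-étale map $R_{\mathfrak p}\to R_1$ to a good local ring with separably closed residue field. Then every étale $R$-algebra $S$ is good.*

*Proof.* Suppose that $E$ is admissible over $S[t]$ and that $\operatorname{Bad}(E)$ is nonempty. Choose a minimal prime $\mathfrak q$ of this closed set, and choose $R_1$ for the prime of $R$ below $\mathfrak q$. Let $S_1$ be a local ring of $S\otimes_RR_1$ at a prime above both $\mathfrak q$ and the maximal ideal $\mathfrak m_1$ of $R_1$.

The map $S_{\mathfrak q}\to S_1$ is local and ind-étale, so only the closed point lies above $\mathfrak q$. By minimality of $\mathfrak q$, the bad locus of $E_{S_1}$ is contained in the closed point.

The map $R_1\to S_1$ is essentially étale with trivial residue field extension. Therefore
$$S_1=(R_1[y]/P)_{(\mathfrak m_1,y)},\qquad r:=P(0)\in\mathfrak m_1,\qquad P'(0)\in R_1^\times.$$
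In particular $R_1/r\cong S_1/r$.

The torsor $E$ has a normalized section over $S_1[1/r][t]$. Use it to glue $E_{S_1}$ to the trivial torsor over $R_1[1/r][t]$. The resulting torsor over $R_1[t]$ is trivial at $t=0$. It is admissible, because primes containing $r$ lift to $S_1$ with the same residue field. So it is trivial.

Thus $E$ is trivial over $S_1[t]$. By Theorem A it is trivial over $S_{\mathfrak q}[t]$, a contradiction. ∎

## 5. A lifting lemma, and dimension two

**Lemma 5.1.** *Let $V$ be a valuation ring, $\mathfrak p\subset V$ a prime, and $\Lambda=V[y_1,\dots,y_s,v^{\pm1}]$. Every $\bar\theta\in G((\Lambda/\mathfrak p\Lambda)[t])$ with $\bar\theta(0)=1$ lifts to some $\theta\in G(\Lambda[t])$ with $\theta(0)=1$.*

*Proof.* We have $V=V_{\mathfrak p}\times_{k(\mathfrak p)}V/\mathfrak p$. This square stays cartesian after tensoring with the flat algebra $\Lambda[t]$, and after applying $G$. So we may replace $V$ by $V_{\mathfrak p}$ and assume that $\mathfrak p$ is maximal. Let $k=V/\mathfrak p$.

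We claim that the local ring $D=V\times_kV$ is good. Apply Lemma 4.2 to the class of all such rings. We have $D(z)=V(z)\times_{k(z)}V(z)$, and the localizations of $D$ at nonmaximal primes are valuation rings.

It remains to treat an admissible torsor over $D[z]$. It has normalized sections over both copies of $V[z]$. Over $k[z]$ these differ by some $\gamma\in G(k[z])$ with $\gamma(0)=1$. By (T6), $\gamma=c\,\varepsilon$ with $c\in G(k)$ and $\varepsilon$ a product of root elements. Since $c=\varepsilon(0)^{-1}$, the element $\gamma$ is itself a product of root elements, so it lifts to $G(V[z])$. After we correct one section by this lift, the two sections glue. This proves the claim.

By Lemma 4.1, the ring $D[y_1,\dots,y_s,v^{\pm1}]=\Lambda\times_{\Lambda/\mathfrak p\Lambda}\Lambda$ is good. Glue two trivial torsors over $\Lambda[t]$ along $\bar\theta$. The result is admissible, since $\bar\theta(0)=1$ and every point lies on one of the two copies of $\operatorname{Spec}\Lambda$. Hence it is trivial.

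This means that $\bar\theta=\bar g_1\bar g_2^{-1}$ with $g_1,g_2\in G(\Lambda[t])$. Put $g=g_1g_2^{-1}$ and $\theta=g\cdot g(0)^{-1}$. ∎

**Proposition 5.2.** *Every regular local ring $A$ of dimension $2$ is good.*

*Proof.* By Lemma 4.2 it suffices to treat an admissible torsor $E$ over $A[z]$. Let $\varpi$ be a regular parameter, so that $O=A/\varpi$ is a discrete valuation ring. By (T5) and (T1), $E$ is trivial over $A[1/\varpi][z]$ and over $O[z]$.

Let $\Lambda$ be the localization of $A[z]$ at all monic polynomials, and let $\hat\Lambda$ be its $\varpi$-adic completion. The ring $\bar\Lambda=\Lambda/\varpi$ is the localization of $O[z]$ at all monic polynomials. It is a principal ideal domain, and $\mathrm{SL}_2(\bar\Lambda)$ is generated by elementary matrices [Lam, §IV.6]. Elementary matrices lift, so $\mathrm{SL}_2(\Lambda)$ acts transitively on $\mathbb P^1(F)$, where $F=\operatorname{Frac}\bar\Lambda$.

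The ring $\hat\Lambda$ is a Noetherian domain in which $\varpi$ is prime. Let $\mathcal O$ be the completion of $\hat\Lambda_{(\varpi)}$. It is a discrete valuation ring with residue field $F$. Put $K=\operatorname{Frac}\mathcal O$, and let $I\subset G(\mathcal O)$ be the standard Iwahori subgroup. We use two standard facts [IM, BT].

- The group $G(K)$ is generated by $I$, by the parahoric subgroups $\mathcal P_i\supset I$ attached to the simple affine roots, and by elements of $G(\mathbb Z[\varpi^{\pm1}])$ that normalize $I$.
- For each $i$ there is a homomorphism $\mathrm{SL}_2\to G$ over $\mathbb Z[\varpi^{\pm1}]$ that maps $\mathrm{SL}_2(\mathcal O)$ into $\mathcal P_i$ and identifies $\mathcal P_i/I$ equivariantly with $\mathbb P^1(F)$.

Put $\Gamma=G(\Lambda[1/\varpi])$. The transitivity above gives $\mathcal P_i\subset\Gamma I$. Hence $\Gamma I$ is stable under right multiplication by all the generators and their inverses. So $G(K)=\Gamma I$.

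Choose a section $\sigma$ of $E$ over $\Lambda[1/\varpi]$. By smoothness, a section over $\bar\Lambda$ lifts to a section $\tau$ over $\hat\Lambda$. Write $\tau=\sigma\gamma$ with $\gamma\in G(\hat\Lambda[1/\varpi])$, and factor $\gamma=\gamma_1\gamma_2$ with $\gamma_1\in\Gamma$ and $\gamma_2\in I$. Since $\hat\Lambda[1/\varpi]\cap\mathcal O=\hat\Lambda$, we have $\gamma_2\in G(\hat\Lambda)$.

The sections $\sigma\gamma_1$ and $\tau\gamma_2^{-1}$ therefore glue to a section over $\Lambda$. So $E$ is trivial after inverting a monic polynomial, and (T2) applies. ∎

## 6. The monomial models

**Lemma 6.1 (blowing down).** *Let $B$ be a ring and $a,b\in B$, with $a$ a nonzerodivisor. Put $J=\sqrt{(a,b)}$ and*
$$X=\{aT_1=bT_0\}\subset\mathbb P^1_B.$$
*Then $\Gamma(X,\mathcal O_X)=B$. Every $G$-torsor $\mathcal E$ over $X$ that is trivial over $\mathbb P^1_{B/J}\subset X$ is the pullback of a $G$-torsor over $B$.*

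*Proof.* The first assertion follows from the exact sequence $0\to\mathcal O(-1)\to\mathcal O\to\mathcal O_X\to0$ on $\mathbb P^1_B$.

For the second, write $B$ as the union of its finitely generated subrings $B_i$ containing $a$ and $b$. Then $B/J=\operatorname{colim}B_i/\sqrt{(a,b)B_i}$. So we may assume that $B$ is Noetherian.

The obstruction to lifting a section of $\mathcal E$ from $X_{B/J^n}$ to $X_{B/J^{n+1}}$ lies in
$$H^1\big(\mathbb P^1_{B/J},\ \operatorname{Lie}G\otimes J^n\mathcal O_X/J^{n+1}\mathcal O_X\big).$$
This group vanishes, because the sheaf is a quotient of a finite free sheaf on a projective line over an affine base. We obtain compatible sections for all $n$. By [EGA III, 5.4.1] they come from a section over $X_{\hat B}$, where $\hat B$ is the $J$-adic completion.

Put $F=\operatorname{Spec}\Gamma(\mathcal E,\mathcal O_{\mathcal E})$. Its formation commutes with flat base change on $B$, and it carries a $G$-action. Over $\hat B$ it is the trivial torsor, by the first assertion. Over $B_a$ and $B_b$ it equals $\mathcal E$, because $X\to\operatorname{Spec}B$ is an isomorphism there.

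These three rings form a faithfully flat cover of $B$, so $F$ is a torsor. The equivariant map $\mathcal E\to F\times_BX$ is then an isomorphism. ∎

It is convenient to allow zero exponents, which amounts to adjoining polynomial variables to a model. By a *monomial ring* we mean
$$R=V[x_1,\dots,x_n]/(x_1^{e_1}\cdots x_n^{e_n}-\pi),$$
where the $e_i\geq0$ are not all zero and one of the following holds:

- $V$ is a valuation ring, $\pi\neq0$, and all $e_i\le1$;
- $V$ is a discrete valuation ring with uniformizer $\pi$.

In both cases,
$$R[1/\pi]\text{ is a localization of a polynomial ring over a valuation ring.}\tag{6.1}$$
In the first case the valuation ring is $V[1/\pi]$. In the second, a monomial change of the invertible variables turns the equation into $y^d=\pi$, with $d=\gcd(e_i)$. The valuation ring is then the field $(\operatorname{Frac}V)[y]/(y^d-\pi)$.

**Proposition 6.2.** *Every monomial ring $R$ is good.*

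*Proof.* Let $r$ be the number of nonzero exponents. We use lexicographic induction on $(r,\sum e_i)$, letting $V$, $\pi$ and $n$ vary.

If $r=1$, then $R$ is a polynomial ring over a valuation ring, so it is good. If $\pi$ is a unit, $R$ is good by (6.1). So assume that $\pi$ is a nonunit and that $e_1\ge e_2\geq1$. Write
$$a=x_1,\qquad v=x_2,\qquad y=(x_3,\dots,x_n),\qquad \mu=x_3^{e_3}\cdots x_n^{e_n}.$$

**Step 1: $R[1/v]$ is good.**

By (6.1) and Lemma 4.1, it suffices to show that $R_{\mathfrak p}(z)$ is good for each prime $\mathfrak p$ with $\pi\in\mathfrak p$ and $v\notin\mathfrak p$.

In $R[1/v][z^{\pm1}]$ change coordinates to $a'=az^{-e_2}$ and $v'=vz^{e_1}$. The equation becomes $a'^{e_1}v'^{e_2}\mu=\pi$. The image of $v'$ in $k(\mathfrak p)(z)$ is transcendental over $k(\mathfrak p)$. Hence $R_{\mathfrak p}(z)$ is a localization of
$$V'[a',y,z]/(a'^{e_1}\mu-\pi v'^{-e_2}),\qquad V'=V_{\mathfrak p\cap V}(v').$$
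This is a monomial ring with $r-1$ nonzero exponents, so it is good by induction.

**Step 2: the blow-down.**

Put
$$B=V[a,b,y]/(a^{e_1-e_2}b^{e_2}\mu-\pi).$$
This monomial ring is good by induction, and $R=B[v]/(av-b)$. The prime element $a$ of $V[a,b,y]$ does not divide the defining equation, so $a$ is a nonzerodivisor in $B$.

Let $X$ and $J$ be as in Lemma 6.1. Then $X$ is covered by $\operatorname{Spec}R$ and $\operatorname{Spec}R^-$, where $R^-=B[w]/(a-bw)$. The two charts meet in $\operatorname{Spec}R[1/v]$, with $w=1/v$.

The ideal $\sqrt{\pi V}$ is prime, so $\bar V=V/\sqrt{\pi V}$ is a valuation ring. We have $B/J=\bar V[y]$ and $R/JR=\bar V[y,v]$.

**Step 3: descending a torsor to $B$.**

Let $E$ be admissible over $R[t]$. The rings $R[1/v]$ and $\bar V[y,v]$ are good. So $E$ has normalized sections $\sigma$ over $R[1/v][t]$ and $\tau$ over $\bar V[y,v][t]$. Over $\bar V[y,v^{\pm1}][t]$ we have $\tau=\sigma\bar\theta$ with $\bar\theta(0)=1$.

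By Lemma 5.1, $\bar\theta$ lifts to $\theta\in G(V[y,v^{\pm1}][t])$ with $\theta(0)=1$. Map $\theta$ to $G(R[1/v][t])$ and replace $\sigma$ by $\sigma\theta$. Now $\sigma$ is still normalized, and it agrees with $\tau$ where both are defined.

Use $\sigma$ to glue $E$ to the trivial torsor over $R^-[t]$. This gives a torsor $\mathcal E$ over $X\times\mathbb A^N$. It is trivial over $\mathbb P^1_{(B/J)[t]}$, because $\sigma$ and $\tau$ agree. It is trivial over $X\times\{0\}$, because $\sigma$ is normalized. By Lemma 6.1 applied to $B[t]$, it is the pullback of a torsor $F$ over $B[t]$.

We check that $F$ is admissible. The torsor $F(0)$ is affine over $B$ and has an $X$-point. Since $\Gamma(X,\mathcal O_X)=B$, it has a $B$-point. Next, every prime $\mathfrak p$ of $B$ lifts to a point of $X$ with the same residue field. As $\mathcal E$ is admissible on both charts, $F$ is trivial over $k(\mathfrak p)(t)$.

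Since $B$ is good, $F$ is trivial. Hence so is $E$. ∎

## 7. Proofs of Theorem B and the corollaries

**Proposition 7.1.** *Every ind-smooth algebra over a model is good.*

*Proof.* Smooth algebras are locally étale over polynomial rings. By Lemma 4.1, it therefore suffices to check the hypothesis of Lemma 4.3 in two cases:

1. $R=W[x_1,\dots,x_n]$, where $W$ is a valuation ring or a regular local ring of dimension $2$;
2. $R$ is a monomial ring over $W=V$.

Let $\mathfrak p$ be a prime of $R$. In case 2 we may assume that $\pi\in\mathfrak p$, since otherwise (6.1) puts $R_{\mathfrak p}$ in case 1.

Choose a set $\Sigma$ of indices such that the $x_i$ with $i\in\Sigma$ give a transcendence basis of $k(\mathfrak p)$ over $k(\mathfrak p\cap W)$. Let $W'$ be the local ring of $W[x_i:i\in\Sigma]$ below $\mathfrak p$. It is obtained from $W_{\mathfrak p\cap W}$ by iterating $A\mapsto A(z)$. So $W'$ and $W'^{\mathrm{sh}}$ are valuation rings or regular local rings of dimension $2$. Put
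$$R'=R\otimes_{W[x_i:\,i\in\Sigma]}W'^{\mathrm{sh}}.$$

In case 1, $R'$ is a polynomial ring over $W'^{\mathrm{sh}}$. It is good by (T5), Proposition 5.2 and Lemma 4.1.

In case 2, $R'$ is defined over $W'^{\mathrm{sh}}$ by the equation
$$\prod_{j\notin\Sigma}x_j^{e_j}=\pi\prod_{i\in\Sigma}x_i^{-e_i}.$$
The right side is a unit multiple of $\pi$. Some exponent on the left is positive, because $\pi\in\mathfrak p$. So $R'$ is a monomial ring, and it is good by Proposition 6.2.

Let $R_1$ be a local ring of $R'$ above $\mathfrak p$. It is good and ind-étale over $R_{\mathfrak p}$. Its residue field is algebraic over that of $W'^{\mathrm{sh}}$, hence separably closed. ∎

**Proof of Theorem B.** Let $\mathfrak m$ be a maximal ideal of $A$. Then $E(0)$ is trivial over $A_{\mathfrak m}$. A Nisnevich-locally trivial torsor is trivial over every field-valued point. Over $A_{\mathfrak m}^{\mathrm{sh}}$ the group $G$ is split, and $E$ is therefore admissible.

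By Proposition 7.1, $E$ is trivial over $A_{\mathfrak m}^{\mathrm{sh}}[t]$. By Theorem A, it is trivial over $A_{\mathfrak m}[t]$. By (T1), it is extended. This gives the asserted surjectivity on $H^1$. Injectivity follows by setting $t=0$. ∎

In the remaining proofs we use Popescu's theorem that a regular homomorphism of Noetherian rings is ind-smooth [SP, Tag 07GC].

**Proof of Corollary C.** Each local ring of $A$ is ind-smooth over a field or a discrete valuation ring, so Theorem B applies. Over such a local ring, every generically trivial $G$-torsor is trivial ([ČF]; see also [Liu, Theorem 1.2]). Hence $H^1_{\mathrm{Zar}}(A,G)=H^1_{\mathrm{Nis}}(A,G)$. ∎

**Proof of Corollary D.** Put $S=A_{\mathfrak m}^{\mathrm{sh}}$. If $S$ contains a field, it is ind-smooth over its prime field, which is a model.

Otherwise, since $p\nmid e_1$, every unit of $S$ is an $e_1$-th power. After rescaling $x_1$, we have $p=x_1^{e_1}\cdots x_n^{e_n}$. Let $R_0$ be the local ring at $(X_1,\dots,X_n)$ of the model
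$$\mathbb Z_{(p)}[X_1,\dots,X_n]/(X_1^{e_1}\cdots X_n^{e_n}-p).$$
It is excellent and regular, with regular parameters $X_i$ and residue field $\mathbb F_p$.

The local map $R_0\to S$ given by $X_i\mapsto x_i$ sends these parameters to a regular sequence, so it is flat. Its closed fibre $S/(x_1,\dots,x_n)$ is regular, hence geometrically regular over $\mathbb F_p$.

By André's theorem [An], a flat local map of Noetherian local rings with excellent source and geometrically regular closed fibre is regular. So $S$ is ind-smooth over the model, and Theorem B applies. For projective modules take $G=\mathrm{GL}_r$, all of whose torsors are Zariski-locally trivial. ∎

**Proof of Corollary E.** By (T1) it suffices to treat a regular local ring $A$. Every such ring is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$ [Po2]. So we may assume that $A$ is excellent. The map from $A$ to the completion of $A^{\mathrm{sh}}$ is then faithfully flat and regular, hence ind-smooth. Apply Theorem A with $G=\mathrm{GL}_r$. ∎
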